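\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=(\roman*)}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bK}{\bar K}
\newcommand{\cV}{\mathcal V}
\newcommand{\Isom}{\operatorname{Isom}}

\title{On the ends of asymptotically flat manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the ends of complete Riemannian manifolds with $|Rm|\le K(r)/r^2$, where $K$ is nonincreasing and $K(s)/s$ is integrable. In every dimension, each end is asymptotic at an explicit rate to a flat end or to a quotient of the product of the Taub-NUT end with a Euclidean space. Nothing is assumed about holonomy, volume growth or Ricci curvature. This removes the holonomy hypothesis from the structure theorem of Chen and Li, and extends the coordinates at infinity of Bando, Kasue and Nakajima to collapsed ends.
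\end{abstract}

\tableofcontents

\section{Introduction}

How far does the decay of curvature determine a manifold near infinity? Let $(M^n,g)$, $n\ge2$, be complete, connected and noncompact, and let $r$ be the distance from a point $p$. As in \cite{CL}, we call $M$ \emph{asymptotically flat} if, for $r\ge1$,
\begin{equation}\tag{AF}\label{AF}
|Rm|\le \frac{K(r)}{r^2},\qquad K>0\text{ nonincreasing},\qquad \int_1^\infty\frac{K(s)}s\,ds<\infty .
\end{equation}
Such a manifold has finitely many ends \cite{Ab} and a unique tangent cone at infinity \cite{Ka}. The integral condition cannot be relaxed: whenever the integral diverges, every open surface has a complete metric obeying the curvature bound \cite[Theorem C]{Ab}.

The ends have been described under several further hypotheses. Eschenburg and Schroeder \cite{ES} classified the flat ones. Bando, Kasue and Nakajima \cite{BKN} showed that those of Euclidean volume growth are asymptotically locally Euclidean (ALE). The tangent cones of simply connected ends were determined by Petrunin and Tuschmann \cite{PT} and by Li and Sun \cite{LS}, following \cite{GPZ}. In dimension four, hyperk\"ahler ends were classified in \cite{Mi,CC,SZ}. Li and Zhang \cite{LZ} have just classified the tangent cones of Ricci-flat $4$-manifolds with quadratic curvature decay, and they announce asymptotic models for these manifolds.

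For collapsed ends in arbitrary dimension, the most general result we know is due to Chen and Li, who extended work of Minerbe \cite{Mi}; see also \cite{Ni}. They assume \emph{strong holonomy control}:
\begin{equation}\tag{SHC}\label{SHC}
\begin{gathered}
\text{for some $\kappa\in(0,1/2)$, the holonomy of geodesic loops of length}\\
\text{less than $\kappa r$ tends uniformly to the identity as $r\to\infty$.}
\end{gathered}
\end{equation}
Their main theorem \cite[Theorem 1.2]{CL} says that \eqref{AF} and \eqref{SHC} make each end a torus bundle over an ALE end, with fibers converging to a flat torus. Both \eqref{SHC} and this conclusion fail for the quotient of $\R^3$ by an irrational screw motion, so a general theorem has to allow twisted models.

We show that two families of \emph{model ends} suffice. They are defined precisely in Section \ref{S:models}.
\begin{itemize}
\item[(F)] Quotients of the universal cover of $(\R^l\setminus B)\times\R^{n-l}$, where $B$ is a ball and $1\le l\le n$. For $l=1$ we take one component.
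\item[(N)] Quotients of the product of $\R^{n-4}$ with the Hopf circle bundle over $\R^3\setminus B$, with fibers of constant length. Here we put $l=3$. Up to an error $O(1/r)$, this is Taub-NUT times $\R^{n-4}$.
\end{itemize}
To measure the error, set
\[
K_0(r)=\int_r^\infty\frac{K(s)}s\,ds,\qquad \bK(r)=K_0(r)+\frac1r\int_1^rK(s)\,ds .
\]
Both functions decrease to zero. Our main theorem is the following.

\begin{thm}\label{T:main}
Let $(M^n,g)$ satisfy \eqref{AF}. For every end of $M$ there are a model end $(E_0,g_0)$ and a diffeomorphism $\Phi$ from a neighborhood of the end onto $E_0$ such that
\begin{equation}\label{E:main}
|\Phi^*g_0-g|+r|\na\Phi^*g_0|=O(\bK(r)).
\end{equation}
If in addition
\begin{equation}\tag{HOAF}\label{HOAF}
|\na^kRm|=O(r^{-2-k}K(r))\quad\text{for all }k\ge1,
\end{equation}
then $r^k|\na^k\Phi^*g_0|=O(\bK(r))$ for all $k\ge1$.
\end{thm}

Conversely, every model end is an end of a manifold with \eqref{AF}. Since $\bK$ never decays faster than $1/r$, we treat fast decay separately.

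\begin{thm}\label{T:fast}
Let $(M^n,g)$ satisfy \eqref{AF} with $\int_1^\infty K<\infty$. Then every end has a model of type \emph{(F)}. Moreover, there are $c>0$ and a smooth flat metric $g_1$ outside a compact set such that
\[
|g_1-g|+r|\na g_1|=O\Big(\frac1r\int_{cr}^\infty K(s)\,ds\Big).
\]
\end{thm}

If $|Rm|=O(r^{-2-\tau})$ with $\tau>0$, these theorems give the error $r^{-\tau}$ for $\tau\ne1$ and $r^{-1}\log r$ for $\tau=1$. All these rates are sharp; see Section \ref{S:sharp}.

\begin{cor}\label{C:main}
Let $E$ be an end of a manifold with \eqref{AF}, and let $l$ be the integer attached to its model.
\begin{enumerate}
\item $E$ is diffeomorphic to a flat end. Its fundamental group is virtually abelian, and its cross-section is finitely covered by a torus or by $S^k\times\mathbb T^{n-1-k}$.
\item A finite cover of $E$ is a principal $\mathbb T^{n-l}$-bundle over an end of $\R^l$, and the torus acts by isometries of $g_0$.
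\item $r^{-l}\operatorname{vol}(E\cap B(p,r))$ has a finite positive limit.
\item If $l\ge3$, the tangent cone of $E$ at infinity is $\R^l/G$, where $G\subset O(l)$ is compact with abelian identity component. If $l\le2$, it is a ray, a plane sector or a cone over a circle.
\item If $E$ is simply connected, it is asymptotic to $\R^n$, or $n=4$ and it is asymptotic to Taub-NUT.
\end{enumerate}
\end{cor}

The tangent cones in (v) were known from \cite{PT,LS}, which need only $|Rm|=o(r^{-2})$ and a cone structure at infinity. Under \eqref{SHC} we recover the fibration of Chen and Li (Remark \ref{R:SHC}). Their estimates concern local charts and are stated in terms of $K(r/2)$, while \eqref{E:main} compares $g$ with one global model.

Let us outline the proof, which uses neither short geodesic loops as generators nor the fibration theorems of collapsing theory. Parallel transport to infinity along outgoing geodesics defines an exactly flat connection close to the Levi-Civita connection. Its holonomy is a representation $A:\pi_1(E)\to O(n)$. We make no attempt to keep $A$ small, and instead carry out every construction $A$-equivariantly on the universal cover. The speed at which a geodesic escapes turns out to be the length of the projection of its asymptotic direction to a fixed subspace $L\subset\R^n$. We foliate the end by geodesics with directions in $L$ and identify the cross-section from their Jacobi fields. Averaging over a torus and smoothing then give $\Phi$.

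Several ingredients have precedents. Parallel transport through infinity was used in pinched negative curvature by Belegradek and Kapovitch \cite{BeK}. The Key Lemma of \cite{PT} shows, by collapsing theory, that large spheres in a simply connected end look locally like $S^{l-1}\times\R^{n-l}$; Proposition \ref{P:L} is a global version of this for all ends. Reading the asymptotics from Jacobi fields goes back to \cite{BKN}, and our smoothing uses the almost linear functions of Jost and Karcher \cite{JK}.

\medskip
\noindent\textbf{Organization of the paper}: Section 2 describes the models and shows that the rates are sharp. Section 3 constructs the flat connection and the smoothing tools. Section 4 finds $L$ and identifies the cross-section. Section 5 proves the results above, and Section 6 lists two open questions.

\section{Examples}

\subsection{Model ends}\label{S:models}

Fix an orthogonal splitting $\R^n=L\oplus W$ with $l=\dim L\ge1$, and let $P$ and $P^\perp$ be the two projections. Let $S$ be the universal cover of a component of the unit sphere of $L$. Thus $S$ is a point if $l=1$, a line if $l=2$, and $S^{l-1}$ otherwise. A \emph{model triple} $(Q,\nu,\zeta)$ consists of a manifold $Q$, a map $\nu$ from $Q$ to the unit sphere of $L$, and a $W$-valued $1$-form $\zeta$, of one of two types.
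\begin{itemize}
\item[(F)] $W'=W$, $Q=S\times W'$, $\nu$ is the natural map, and $\zeta=dz$.
\item[(N)] $l=3$, $0\ne e\in W$, $W'=W\cap e^\perp$, $Q=S^3\times W'$, $\nu$ is the Hopf map, and $\zeta=\omega e+dz$.
\end{itemize}
Here $z$ is the coordinate on $W'$, and $\omega$ is the standard Hopf connection form, with integral $2\pi$ on each fiber. In both cases $Q\to S$ is a principal $W/\Lambda$-bundle with connection form $\zeta$, where $\Lambda=0$ or $\Lambda=2\pi\Z e$. We write the action of $w\in W$ as $y\mapsto y+w$, and its generating field as $w^\#$.

Let $\mathcal G$ be the group of diffeomorphisms $a$ of $Q$ such that $\nu\circ a=A_a\nu$ and $a^*\zeta=A_a\zeta$ for some $A_a\in O(L)\times O(W)$. We call $A_a$ the \emph{linear part} of $a$. Then
\[
\mathcal G=\mathcal K\times\Isom(W'),
\]
where $\mathcal K=\Isom(S)$ in type (F), and $\mathcal K\subset O(4)$ is generated by $U(2)$ and complex conjugation in type (N). In type (N), an element $A\in O(L)\times O(W)$ is a linear part exactly when $Ae=\det(A|_L)e$.

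\begin{defn}
A \emph{model end} is $E_0=(T,\infty)\times Q/\Gamma$, where $T>0$ and $\Gamma\subset\mathcal G$ acts freely, properly discontinuously and cocompactly on $Q$, with the metric
\[
g_0=|dx|^2+|\zeta|^2=dt^2+t^2|d\nu|^2+|\zeta|^2,\qquad x:=t\nu .
\]
\end{defn}

Type (F) is flat. Type (N) has curvature $O(t^{-3})$. It differs by $O(1/t)$ from the $\mathcal G$-invariant Taub-NUT product $U|dx|^2+U^{-1}|e|^2\omega^2+|dz|^2$, where $U=1+|e|/(2t)$. Doubling a model end and smoothing the seam gives a manifold with \eqref{AF}.

\begin{rem}\label{R:B}
If $B\in GL(W)$ commutes with the linear parts of $\Gamma$, then $(Q,\nu,B\zeta)$ is isomorphic to a model triple, on which $\Gamma$ acts with the same linear parts. In type (N), write $Bz=z'+\lambda(z)Be$ with $z'\perp Be$, and use the map $(q,z)\mapsto(\exp(i\lambda(z))q,z')$.
\end{rem}

\subsection{Sharpness of the rates}\label{S:sharp}

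(i) For smooth $K$, consider the surface end
\[
dt^2+f(t)^2d\varphi^2,\qquad f(t)=1+\int_t^\infty(s-t)\frac{K(s)}{s^2}\,ds,\qquad\varphi\in\R/2\pi\Z .
\]
Its curvature is at most $K(t)/t^2$ in absolute value. For large $t$, the shortest essential loop through a point at height $t$ has length between $2\pi f(2t)$ and $2\pi f(t)$. A flat end asymptotic to this one must therefore be a cylinder of circumference $2\pi$. The error near height $t$ is then at least a multiple of $f(2t)-1\ge K_0(4t)/2$. So the term $K_0$ is needed in \eqref{E:main}, and the rate $r^{-\tau}$ cannot be improved for any $\tau>0$.

\medskip\noindent
(ii) Let $g=dt^2+t^2d\varphi^2+\beta^2$, where $\beta=dz+\log t\,d\varphi$ and $\varphi,z\in\R/2\pi\Z$. Then $|\na\beta|=O(t^{-2})$ and $|Rm|=O(t^{-3})$. Suppose that \eqref{E:main} held with error $o(r^{-1}\log r)$. The volume growth forces $l=2$, and $\Gamma=\Z^2$ acts on $Q=\R^2$ by translations. So $\zeta$ gives a closed form on the end with $|\zeta|\to1$ and $|\na\zeta|=o(t^{-2}\log t)$.

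The $z$-circles are $g$-geodesics of length $2\pi$. They lift to almost straight segments in the model, whose displacement is bounded and hence lies in $W$. Thus $|\zeta-\beta|\to0$ after a choice of sign. Integrating along $t$-lines gives $|\zeta-\beta|=o(t^{-1}\log t)$. The constant period of $\zeta$ on the $\varphi$-circles would then be $(2\pi+o(1))\log t$, which is absurd. So the logarithm is needed when $\tau=1$.

\section{Preliminary results}

From now on $M$ satisfies \eqref{AF}. Unless we say otherwise, $O$ and $o$ refer to $r\to\infty$ and are uniform. The function $r\bK(r)=K_0(1)+\int_1^rK_0$ is increasing, so $1/r=O(\bK(r))$ and $\bK(r/2)\le2\bK(r)$. Exterior derivatives of continuous forms are taken in the sense of distributions. We write $c_v(t)=\exp(tv)$.

\subsection{Jacobi fields and rays}

Fix $R_0\ge2$ with $K_0(R_0/2)\le1/8$.

\begin{lem}\label{L:J}
Let $s\ge R_0$, and let $c:[s,T)\to M$ be a unit speed geodesic with $r(c(t))\ge t/2$. Let $J$ be a Jacobi field along $c$, written in a parallel frame, and put $\|J\|=|J(s)|/s+|J'(s)|$.
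\begin{enumerate}
\item $|J(t)|\le2t\|J\|$, $|J'(t)|\le2\|J\|$, and $|J'(t')-J'(t)|\le8K_0(t/2)\|J\|$ for $t'\ge t$.
\item If $T=\infty$, then $|J(t)-J(s)-(t-s)J'(\infty)|\le8K_0(s/2)\big(|J(s)|+t|J'(\infty)|\big)$.
\item If moreover $J'(\infty)=0$, then $J(\infty)$ exists and $|J(t)-J(\infty)|\le8K_0(t/2)|J(s)|$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $J''=-\mathsf RJ$ with $\int_t^Tu|\mathsf R(u)|\,du\le4K_0(t/2)$. Put $m(t)=|J(s)|/s+\sup_{[s,t]}|J'|$. Then $|J(t)|\le t\,m(t)$, so $m\le\|J\|+m/2$, and (i) follows. For (ii), write
\[
J(t)=J(s)+(t-s)J'(\infty)+\int_s^\infty(\min(t,u)-s)\,\mathsf R(u)J(u)\,du .
\]
For $a\ge0$ and $b>0$ we have $\min(t,u)(a+bu)\le u(a+bt)$. So the integral operator has norm at most $4K_0(s/2)\le1/2$ with respect to $\sup_t|J(t)|/(a+bt)$. Take $a=|J(s)|$ and let $b$ decrease to $|J'(\infty)|$. In case (iii) this gives $|J|\le2|J(s)|$, and we integrate the equation twice from infinity.
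\end{proof}

If $Y$ is the velocity of a path $v(\tau)$ of unit vectors with base points $y(\tau)\neq p$, put $\|Y\|=|y'|/r(y)+|\na_\tau v|$. Let $d_*$ be the resulting distance between unit vectors. Let $\mathcal R$ be the set of velocities $\sigma'(s)$, $s\ge R_0$, of rays $\sigma$ from $p$.

\begin{lem}\label{L:shadow}
Let $v\in T_yM$ be a unit vector with $d_*(v,\sigma'(s))<\ep\le1/20$, where $\sigma'(s)\in\mathcal R$. Then for all $t\ge0$,
\[
d_*(c_v'(t),\sigma'(s+t))\le10\ep,\qquad r(c_v(t))\ge(1-5\ep)(r(y)+t).
\]
\end{lem}

\begin{proof}
Join $\sigma'(s)$ to $v$ by a path $v_\tau$ of length less than $\ep$. Its base points satisfy $|\log(r/s)|\le\ep$. The geodesics $c_\tau(t)=c_{v_\tau}(t-s)$ have variation fields with $\int\|J_\tau\|\,d\tau\le2\ep$. As long as $r(c_\tau(t))\ge t/2$ for all $\tau$, Lemma \ref{L:J} gives $\int|J_\tau(t)|\,d\tau\le4\ep t$ and $\int|J'_\tau(t)|\,d\tau\le4\ep$. Since $r(c_0(t))=t$, this implies $r(c_\tau(t))\ge(1-4\ep)t$. By continuity these bounds hold for all $t\ge s$, and they give both assertions.
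\end{proof}

Call a unit vector at $y$ \emph{radial} if it is the final velocity of a minimal geodesic from $p$ to $y$.

\begin{lem}\label{L:V}
\leavevmode
\begin{enumerate}
\item If $w_i$ is radial at $y_i$ and $r(y_i)\to\infty$, then along a subsequence $d_*(w_i,\sigma'(r(y_i)))\to0$ for some ray $\sigma$.
\item Outside a compact set there is a smooth unit field $V$ such that all radial vectors are $V+o(1)$. If $d_*(v,\mathcal R)<\ep\le1/20$, then $|v-V|^2\le100\ep+o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
The minimal geodesics in (i) subconverge to a ray. Apply Lemma \ref{L:shadow} with $s=R_0$.

For (ii), let $w$ be radial at $y$, let $v\in T_yM$ satisfy $d_*(v,\mathcal R)<\ep$, and put $a=r(y)/4$. Then $r(\exp_y(av))\ge5a(1-5\ep)$ and $r(\exp_y(-aw))=3a$. By Rauch comparison, $\exp_y$ is $(1+o(1))$-Lipschitz on the ball of radius $a$. Hence $|v+w|\ge2-25\ep-o(1)$, so $|v-w|^2\le100\ep+o(1)$. By (i), radial vectors are at distance $o(1)$ from $\mathcal R$. So those at $y$ form a set of diameter $o(1)$. This set is upper semicontinuous in $y$, and a partition of unity gives $V$.
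\end{proof}

In particular $d_*(V,\mathcal R)=o(1)$. By the first variation formula, along any smooth unit speed curve $c$,
\begin{equation}\label{E:first}
(r\circ c)'=\la c',V\ra+o(1)\quad\text{almost everywhere.}
\end{equation}
For large $R$, the flow of $V$ therefore makes $\{r>R\}$ a topological product with compact cross-section. It has finitely many components. We fix one of them, $E$, with universal cover $\tilde E$ and deck group $\Gamma$. Increasing $R$ does not change $\Gamma$, and we do so freely.

Let $\mathcal U$ be the set of unit vectors over $\tilde E$ at angle less than $1/30$ from $V$. It is simply connected. By Lemma \ref{L:shadow}, the corresponding geodesics of $M$ satisfy
\begin{equation}\label{E:escape}
r(c_v(t))\ge\tfrac34(r(y)+t),\qquad v\in\mathcal U_y,\ t\ge0 .
\end{equation}
So Lemma \ref{L:J} applies to them, with initial time $s=r(y)$.

Let $\mathcal C_y\subset T_y\tilde E$ be the open convex cone of nonzero vectors at angle less than $10\delta$ from $V$. By Lemmas \ref{L:shadow} and \ref{L:V}, we can fix $\delta\in(0,10^{-3})$ so that, for unit $v\in\mathcal C_y$, the velocity $c_v'(t)$ stays at angle less than $1/30$ from $V$. By \eqref{E:first}, $c_v$ then stays in $\tilde E$, and $c_v'(t)\in\mathcal U$ for all $t\ge0$.

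\subsection{A flat connection at infinity}

For $Y\in T_v\mathcal U$, let $J_Y$ be the corresponding Jacobi field along $c_v$.

\begin{prop}\label{P:flat}
There are a homomorphism $A:\Gamma\to O(n)$ and linear isometries $\Theta_v:T_y\tilde E\to\R^n$, depending in a $C^1$ way on $v\in\mathcal U$, with the following properties.
\begin{enumerate}
\item $\Theta_{\gamma v}\circ d\gamma=A_\gamma\Theta_v$ for $\gamma\in\Gamma$.
\item $|\na_Y\Theta|\le CK_0(r/2)\|Y\|$. For unit $v\in\mathcal C_y$, the frame $\Theta_{c_v'(t)}$ is parallel along $c_v$.
\item The map $N(v)=\Theta_v(v)$ satisfies $dN(Y)=J_Y'(\infty)$, where $J_Y$ is written in the parallel frame with initial value $\Theta_v$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal E\to\mathcal U$ be the pullback of $TM$ by the base point map. Parallel transport along $c_v$ identifies $\mathcal E$ with the pullback of $TM$ by $v\mapsto c_v(t)$. This gives a $\Gamma$-invariant metric connection $\na^t$ on $\mathcal E$, with $\na^0=\na$. Under this identification,
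\[
\partial_t\na^t_Y=Rm(c_v'(t),J_Y(t)),\qquad \operatorname{curv}(\na^t)(Y,Y')=Rm(J_Y(t),J_{Y'}(t)).
\]
By \eqref{E:escape} and Lemma \ref{L:J}(i), the first expression has integral at most $CK_0(r/2)\|Y\|$ in norm. So $\na^t$ converges locally uniformly to a continuous metric connection $D$. The second expression tends to zero locally uniformly.

The holonomy of a metric connection around the boundary of a disc differs from the identity by at most the integral of the norm of the curvature. Hence $D$ has trivial holonomy on $\mathcal U$. Let $\Theta$ be a $D$-parallel orthonormal trivialization. It is $C^1$ because $D$ is continuous, and the invariance of $D$ gives (i).

If $Y$ generates the geodesic flow, then $J_Y=c_v'$, so $D_Y=\na_Y$. With the bound on $D-\na$, this proves (ii). Finally, the tautological section $v$ satisfies $\na^t_Yv=J_Y'(t)$, which gives (iii).
\end{proof}

A function or form $\beta$ with values in $\R^n$ is \emph{equivariant} if $\gamma^*\beta=A_\gamma\beta$ for all $\gamma$. Equivalently, it is defined on $E$ and takes values in the flat bundle $\tilde E\times_\Gamma\R^n$. An example is the orthonormal coframe $\theta_y=\Theta_{V(y)}$.

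For $|w|\le2\delta r(y)$, the parallel translates of $V(y)$ along $c_w|_{[0,1]}$ stay within distance $3\delta$ of $\mathcal R$, hence in $\mathcal U$. So if $\Pi_w$ is parallel transport along this segment, (ii) gives
\begin{equation}\label{E:par}
\theta_{\exp_yw}\circ\Pi_w=\theta_y+O(K_0(r/4)).
\end{equation}

Extend $N$ to be homogeneous of degree one, and let $N_y$ be its restriction to $\mathcal C_y$. Then $dN_y=\theta_y+o(1)$. So $N_y$ is a diffeomorphism onto an open cone $\Omega_y\subset\R^n$ containing the ball of radius $5\delta$ about $N(V(y))$.

\subsection{Estimates on local covers}

Give the ball of radius $r(q)/2$ in $T_qM$ the metric $\exp_q^*g$. We use two standard consequences of $r^2|Rm|=o(1)$; see \cite{BuK,JK} and \cite[Section 3]{CL}. First, geodesics of length at most $r/10$ starting in the ball of radius $r/20$ are unique minimizers. Second, on that ball there is a smooth map $F_q$ to $T_qM$ with
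\begin{equation}\label{E:F}
F_q(0)=0,\qquad dF_q(0)=\mathrm{id},\qquad r|\na^2F_q|\le CK(r/2).
\end{equation}
Its components in an orthonormal basis $e_i$ are $\big(d^2(\cdot,-ae_i)-d^2(\cdot,ae_i)\big)/(4a)$ with $a=r/20$, and \eqref{E:F} is Hessian comparison. Under \eqref{HOAF}, these squared distances satisfy $r^k|\na^{k+2}d^2|\le C_kK(r/2)$ for $k\ge1$ (\cite[Appendix B]{Mi}, \cite[Lemma 3.12]{CL}). In that case $r^k|\na^{k+1}F_q|\le C_kK(r/2)$ for all $k\ge1$.

By \eqref{E:F}, $F_q$ is $(1+o(1))$-bi-Lipschitz. Let $c:[0,1]\to\tilde E$ start at $q$ and have length less than $r(q)/20$. Let $w\in T_q\tilde E$ be the endpoint of its development, that is, the integral of $c'$ after parallel transport back along $c$. Integrating $dF_q$ along the lift of $c$ gives
\begin{equation}\label{E:dev}
d(c(1),\exp_qw)=o(r).
\end{equation}
Let $\hat B_q\subset T_qM$ be the ball of radius $\delta r(q)$. After choosing a lift of $q$ to $\tilde E$, \eqref{E:par} and \eqref{E:F} give
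\begin{equation}\label{E:thetaF}
\exp_q^*\theta=\theta_q\,dF_q+O(K_0(r/4))\quad\text{on }\hat B_q .
\end{equation}

The next lemma lets us patch objects on the balls $\hat B_q$ even when they do not descend to $M$.

\begin{lem}\label{L:pou}
There are a locally finite set $\{q_j\}\subset E$ and a smooth function $\lambda\ge0$ on $\bigsqcup_j\hat B_{q_j}$, compactly supported in each ball, such that near infinity
\[
\sum\lambda=1,\qquad\sum r^k|\na^k\lambda|\le C\quad(k=1,2).
\]
The sums are over all preimages of a point of $E$ under the maps $\exp_{q_j}$. Under \eqref{HOAF} such a bound holds for every $k$.
\end{lem}

\begin{proof}
Far out in $E$, choose a maximal set with $d(q_i,q_j)\ge\delta\min(r(q_i),r(q_j))/10$. The balls $B(q_j,\delta r(q_j)/10)$ cover a neighborhood of infinity. The balls $B(q_j,\delta r(q_j))$ have bounded multiplicity, by volume comparison. On each $\hat B_{q_j}$ take a radial cutoff $\chi$, equal to $1$ on the concentric ball of half the radius, with $r^k|\na^k\chi|\le C$.

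Let $n(y)$ be the number of $w\in T_yM$ with $|w|\le\delta r(y)/10$ and $\exp_yw=y$. Some preimage of $y$ lies within $\delta r(q_j)/10$ of the origin of some $\hat B_{q_j}$. The $n(y)$ loops lift from it to geodesics with distinct endpoints, so $\sum\chi\ge n(y)$ at $y$.

On the other hand, each $\hat B_{q_j}$ whose image contains $y$ is covered by $C$ sets of diameter less than $\delta r(y)/10$. Each such set contains at most $n(y)$ preimages of $y$, as one sees by joining them to a fixed one. So $y$ has at most $Cn(y)$ preimages in all, and $\lambda=\chi/\sum\chi$ has the required properties.
\end{proof}

\begin{lem}[Smoothing]\label{L:smooth}
Let $\varepsilon(r)$ be nonincreasing with $K_0(r/4)=O(\varepsilon(r))$. Let $\Pi$ be an orthogonal projection of $\R^n$ commuting with $A(\Gamma)$. Let $\beta=\Pi\theta+O(\varepsilon)$ be a continuous equivariant $1$-form with values in $\Pi\R^n$. Suppose that on each $\hat B_q$ we have $d\beta=da_q$, where $a_q$ is smooth and $|a_q|+r|\na a_q|=O(\varepsilon)$. Then near infinity there is an equivariant $C^1$ function $f$, with values in $\Pi\R^n$, such that $\beta+df$ is smooth and
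\[
|f|/r+|df|+r|\na(\beta+df)|=O(\varepsilon(r/2)).
\]
If \eqref{HOAF} holds and $r^k|\na^ka_q|=O(\varepsilon)$ for all $k$, then $r^k|\na^k(\beta+df)|=O(\varepsilon(r/2))$ for all $k\ge1$.
\end{lem}

\begin{proof}
On $\hat B_{q_j}$ put $\beta_j=\Pi(\theta_{q_j}dF_{q_j}+a_{q_j})$. By \eqref{E:thetaF}, $\beta_j-\beta$ is a closed form of size $O(\varepsilon)$. So it equals $df_j$ with $f_j=O(r\varepsilon)$. Let $f=\sum\lambda f_j$, summed in the flat bundle.

Near a given point, single out one preimage, with data $f_0$ and $\beta_0$. Then
\[
\beta+df=\beta_0+d\sum\lambda\,(f_j-f_0).
\]
Each $f_j-f_0$ is $O(r\varepsilon)$, and it is smooth because its differential is $\beta_j-\beta_0$. This differential is $O(\varepsilon)$, and $r^k|\na^k\beta_j|=O(\varepsilon)$ for the relevant $k\ge1$. The estimates now follow from Lemma \ref{L:pou}.
\end{proof}

\section{Analysis of outgoing geodesics}

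\subsection{The escape rate}

\begin{prop}\label{P:L}
There are an $A(\Gamma)$-invariant subspace $L\ne0$ of $\R^n$, with orthogonal projection $P$, and a smooth equivariant map $\psi:\tilde E\to L$ such that
\[
\psi=rN(V)+o(r),\qquad d\psi=P\theta+o(1).
\]
\end{prop}

\begin{proof}
For $y\in\tilde E$ and $w\in\R^n$ with $|w|\le2\delta$, put
\[
\rho_y(w)=r\big(\exp_y(r(y)\theta_y^{-1}w)\big)/r(y).
\]
These functions are $(1+o(1))$-Lipschitz. We determine their limits.

\emph{Step 1. For $v\in\mathcal C_y$, the limit $h(v)=\lim_{t\to\infty}r(c_v(t))/t$ exists.}

Assume $|v|=1$, and put $q=c_v(t_0)$ and $v_0=c_v'(t_0)$. By Lemmas \ref{L:J}(i) and \ref{L:shadow}, there is $\ep>0$, tending to zero as $t_0\to\infty$, such that $\exp_q$ is $(1+\ep)$-Lipschitz on the convex cone over $\mathcal U_q$, and $r(\exp_q(TV))\ge(1-\ep)T$ for all $T\ge0$. With $b=\ep^{-1/2}$ we get, for all $t>0$,
\[
r(\exp_q(tv_0))\ge(1-\ep)bt-(1+\ep)t\,|bV-v_0|\ge\big(\la V,v_0\ra-C\sqrt\ep\big)t .
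\]
Hence $\liminf r(c_v(t))/t\ge\limsup\la c_v',V\ra$. By \eqref{E:first}, the right side is at least $\limsup r(c_v(t))/t$. So the limit exists.

Define $H_y=h\circ N_y^{-1}$ on $\Omega_y$. It is positive and homogeneous of degree one.

\emph{Step 2. Let $v\in\mathcal C_y$, $\xi=N(v)$ and $h=h(v)$. If $|w|\le2\delta$ and the segment from $\xi$ to $\xi+hw$ lies in $\Omega_y$, then $\rho_{c_v(t)}(w)\to H_y(\xi/h+w)$ as $t\to\infty$.}

Let $v_\tau=N_y^{-1}(\xi+\tau hw)$, and consider the curve $\tau\mapsto c_{v_\tau}(t)$, $0\le\tau\le1$. Along it use the frame $\Theta$ attached to the direction of $c'_{v_\tau}(t)$. By Proposition \ref{P:flat}(iii) and Lemma \ref{L:J}(i), the velocity of the curve in this frame is $t(hw+o(1))$. The path of directions has bounded $d_*$-length. So by Proposition \ref{P:flat}(ii), the frame is within $o(1)$ of the parallel frame starting at $\theta$. By \eqref{E:dev}, the point $c_{v_1}(t)$ is within $o(t)$ of $\exp_{c_v(t)}(th\,\theta^{-1}w)$, and the claim follows. In particular, $H_y$ is locally $1$-Lipschitz.

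\emph{Step 3. If $r(y_i)\to\infty$, there are $y'\in\tilde E$, a unit vector $\nu_0$ and $A_\infty\in\overline{A(\Gamma)}$ such that, along a subsequence,}
\begin{equation}\label{E:limit}
N(V(y_i))\to\nu_0,\qquad\rho_{y_i}(w)\to H_{y'}(A_\infty(\nu_0+w))\quad(|w|\le2\delta).
\end{equation}

By Lemma \ref{L:V} there are a lift $\sigma$ of the tail of a ray and elements $\gamma_i\in\Gamma$ such that $V(\gamma_iy_i)$ is joined to $\sigma'(r(y_i))$ in $\mathcal U$ by a path of length $o(1)$. We may assume $A_{\gamma_i}\to A_\infty$. The vector $N(\sigma')$ is constant; write it as $A_\infty\nu_0$. This gives the first limit.

Take $y'=\sigma(s_0)$ with $s_0$ large. Since $h(\sigma'(s_0))=1$, Step 2 gives $\rho_{\sigma(t)}(w)\to H_{y'}(A_\infty\nu_0+w)$. By \eqref{E:par} and \eqref{E:dev}, $\rho_{\gamma_iy_i}$ has the same limit. Finally, $\rho_{y_i}(w)=\rho_{\gamma_iy_i}(A_{\gamma_i}w)$.

\emph{Step 4. There is one orthogonal projection $P$ with $H_y(\xi)=|P\xi|$ for all $y$ and $\xi$.}

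Fix $y$ and a small ball $B\subset\Omega_y$. Let $W_B$ be the space of $w$ with $\partial_wH_y=0$ almost everywhere on $B$, and let $P_B$ be the projection onto $W_B^\perp$. Given $\xi=N(v)\in B$, apply Steps 2 and 3 to $y_i=c_v(i)$. With $\xi_0=\xi-H_y(\xi)\nu_0$ we obtain
\[
H_y(\xi')=H_{y'}(A_\infty(\xi'-\xi_0))\qquad\text{for all }\xi'\in B.
\]
So on $B$ the function $H_y$ is homogeneous about both $0$ and $\xi_0$. Subtracting the two Euler identities gives $\xi_0\in W_B$. Hence $|P_B\xi|\le|\xi-\xi_0|=H_y(\xi)$. Conversely, almost everywhere on $B$,
\[
H_y(\xi)=\la\na H_y,\xi\ra=\la\na H_y,P_B\xi\ra\le|P_B\xi|.
\]
Thus $H_y^2$ is locally the quadratic form of a projection. As $\Omega_y$ is connected, $H_y=|P_y\,\cdot\,|$ for a single projection $P_y$.

Now fix $\xi$ and let $y$ vary slightly. By Proposition \ref{P:flat}(iii), the variation fields of the geodesics with initial velocity $N_y^{-1}(\xi)$ have $J'(\infty)=0$. By Lemma \ref{L:J} these geodesics stay a bounded distance apart, so they have the same escape rate. Hence $P_y$ is locally constant, and so equal to a constant $P$. Since $H_{\gamma y}(A_\gamma\xi)=H_y(\xi)$, the image $L$ of $P$ is invariant.

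\emph{Step 5. Construction of $\psi$.}

Put $u=rPN(V)$. Setting $w=0$ in \eqref{E:limit} shows that $\nu_0\in L$. Since the sequence $y_i$ was arbitrary, $u=rN(V)+o(r)$ and
\[
r(\exp_yw)=|u(y)+P\theta_yw|+o(r),\qquad|w|\le2\delta r(y).
\]
Apply this at $q$ and at $y=\exp_qw$, where $|w|\le\delta r(q)$. By \eqref{E:par} and \eqref{E:dev},
\[
|u(y)+Pw'|=|u(q)+P\theta_qw+Pw'|+o(r)\qquad\text{for }|w'|\le\delta r(q).
\]
Squaring and comparing the terms linear in $w'$ gives $u(y)=u(q)+P\theta_qw+o(r)$.

So on $\hat B_{q_j}$ the smooth map $u_j=u(q_j)+P\theta_{q_j}F_{q_j}$ satisfies $u_j=u+o(r)$ and $du_j=P\theta+o(1)$. Let $\psi=\sum\lambda u_j$. Then $\psi=u+o(r)$ and
\[
d\psi=\sum\lambda\,du_j+\sum(u_j-u)\,d\lambda=P\theta+o(1).\qedhere
\]
\end{proof}

\subsection{Geodesic coordinates on the end}

Put $W=L^\perp$ and $l=\dim L$. The function $|\psi|$ descends to $E$ and has derivative $1+o(1)$ along $V$. For large $s$, the set $X=\{|\psi|=s\}$ is therefore a smooth compact cross-section of $E$, and its preimage $\tilde X\subset\tilde E$ is its universal cover. We give both the induced metric. The map $\nu=\psi/s$ is an equivariant submersion from $\tilde X$ to the unit sphere of $L$. Let $\cV=\ker d\nu$, a bundle of rank $n-l$. Define
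\[
v(y)=N_y^{-1}(\nu(y)),\qquad\Psi(t,y)=c_{v(y)}(t-s),\qquad(t,y)\in[s,\infty)\times\tilde X .
\]

\begin{prop}\label{P:coord}
For large $s$, the map $\Psi$ is a $\Gamma$-equivariant $C^1$ diffeomorphism onto $\{|\psi|\ge s\}$. In these coordinates $t/2\le r\le2t$, and $|Y|_g$ is comparable to $|Y|+t|d\nu(Y)|$ for $Y\in T\tilde X$.

The coframe $\vartheta=\Theta_{\partial_t\Psi}$ is $C^1$ on $\{|\psi|\ge s\}$, and with $x=t\nu$ it satisfies
\begin{equation}\label{E:coframe}
|\vartheta-\theta|+r|d\vartheta|=O(K_0(r/2)),\qquad\vartheta=dx+\eta+O(\bK(t)).
\end{equation}
Here $\eta$ is a continuous equivariant $\R^n$-valued $1$-form on $\tilde X$, independent of $t$, and $P^\perp\eta:\cV\to W$ is an isomorphism at every point.
\end{prop}

\begin{proof}
In the parallel frames $\Theta_{\partial_t\Psi}$, the differential of $\Psi$ is $\nu\,dt+J(t)$, where $J(t)Y=J_Y(t)$ is a Jacobi field. In this paragraph and the next, $o(1)$ refers to $s\to\infty$. By Propositions \ref{P:flat} and \ref{P:L},
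\[
J_Y'(\infty)=d\nu(Y),\qquad J_Y(s)=s\,d\nu(Y)+P^\perp\theta Y+o(1)|Y| .
\]
Lemma \ref{L:J}(ii) then gives, uniformly in $t\ge s$,
\begin{equation}\label{E:JY}
J_Y(t)=t\,d\nu(Y)+P^\perp\theta Y+o(1)\big(|Y|+t|d\nu(Y)|\big).
\end{equation}
The vectors $\nu$, $d\nu(Y)$ and $P^\perp\theta Y$ are mutually orthogonal, and $|Y|\le2(s|d\nu(Y)|+|P^\perp\theta Y|)$. So $\Psi$ is a local diffeomorphism with the stated bound on $|Y|_g$. The bounds on $r$ follow from \eqref{E:escape}.

Modulo $\Gamma$, the map $\Psi$ is proper. It is the identity on the boundary, and it sends interior points to interior points because $|\psi|$ increases along the geodesics. Hence it is a covering with one sheet. We now fix $s$ and let constants depend on it.

The Jacobi equation and \eqref{E:JY} give $|J_Y'(t)|\le C(|Y|/t+|d\nu(Y)|)$. So the $C^1$ vector field $\partial_t\Psi$ has covariant derivative $O(1/t)$. The first estimate in \eqref{E:coframe} follows from Proposition \ref{P:flat}(ii).

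For $Y\in\cV$ put $\eta(Y)=J_Y(\infty)$. By Lemma \ref{L:J}(iii), $J_Y(t)=\eta(Y)+O(\bK(t))|Y|$, and by \eqref{E:JY}, $P^\perp\eta$ is an isomorphism. For $Y\perp\cV$ put $\eta(Y)=0$. For such $Y$, Lemma \ref{L:J}(i) gives
\[
|J_Y(t)-t\,d\nu(Y)|\le C\Big(1+\int_s^tK_0(u/2)\,du\Big)|Y|\le C\bK(t)|Y|_g .
\]
This proves the second estimate.
\end{proof}

\subsection{The cross-section}

\begin{prop}\label{P:cross}
There is a smooth equivariant $W$-valued $1$-form $\zeta$ on $\tilde X$ such that $(\tilde X,\nu,\zeta)$ is isomorphic to a model triple, and $|P^\perp\eta(Y)-\zeta(Y)|\le\frac12|\zeta(Y)|$ for $Y\in\cV$.
\end{prop}

\begin{proof}
Write $\eta^W=P^\perp\eta$ and $\alpha_t=P^\perp J(t)$. These are continuous equivariant forms on $\tilde X$. By Proposition \ref{P:coord}, for $Y\in\cV$ and any $Y'\in T\tilde X$,
\begin{equation}\label{E:alpha}
|\alpha_t(Y)-\eta^W(Y)|\le C\bK(t)|Y|,\qquad|d\alpha_t(Y,Y')|\le C\bK(t)|Y||Y'| .
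\end{equation}

\textbf{Case 1}: $l\le2$.

Here $\cV$ has codimension at most one, so $d\alpha_t\to0$ uniformly. Let $\mathbb G$ be the Green operator of the Hodge Laplacian on the compact manifold $X$, with coefficients in $\tilde X\times_\Gamma W$. The form $\alpha_t-d^*\mathbb G\,d\alpha_t$ is closed. The correction term tends to zero in $C^0$, by the $L^p$ elliptic estimate and Sobolev embedding. Applying the heat operator for a short time, we obtain a smooth closed equivariant form $\zeta$ as close to $\eta^W$ on $\cV$ as we wish.

Write $\zeta=dz$, and lift $\nu$ to a map $\tilde\nu:\tilde X\to S$. Then $(\tilde\nu,z):\tilde X\to S\times W$ is a local diffeomorphism. The pulled back metric is $\Gamma$-invariant, hence complete. So the map is a covering, and therefore a diffeomorphism.

\textbf{Case 2}: $l\ge3$.

\emph{Step 1. A principal bundle.} Since $X$ is compact, $\cV^\perp$ is a complete Ehresmann connection. So $\nu:\tilde X\to S$ is a fiber bundle. Its fibers are connected, and their fundamental group is a quotient of $\pi_2(S)$.

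For a minimal arc in $S$, let $\tau$ be the horizontal transport between the fibers over its ends. These maps are uniformly Lipschitz. Apply Stokes' theorem to $\alpha_t$ on the strip swept out by a path $c$ in a fiber, and use \eqref{E:alpha} with $t$ large. For every $\ep>0$ we obtain
\begin{equation}\label{E:strip}
\Big|\int_{\tau c}\eta^W-\int_c\eta^W\Big|\le\ep\operatorname{length}(c)+C_\ep ,
\end{equation}
where $C_\ep$ accounts for the two horizontal sides.

By \eqref{E:alpha}, $\eta^W$ is a closed coframe on each fiber. It defines a complete flat metric there, so its local primitives give a transitive action of $W$ on the fiber. The stabilizer is the group of periods of $\eta^W$, and it is discrete. The primitives vary continuously with the fiber, so the action on $\tilde X$ is continuous. It satisfies $\gamma(y+w)=\gamma y+A_\gamma w$. Applying \eqref{E:strip} to high multiples of a loop shows that the stabilizer is the same group $\Lambda$ for all fibers.

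Thus $\tilde X\to S$ is a topological principal $W/\Lambda$-bundle, and the boundary map $\pi_2(S)\to\Lambda$ is onto. Either $\Lambda=0$, or $l=3$ and the class of the bundle generates $\Lambda\cong\Z$. In both cases there is a continuous isomorphism of principal bundles $\iota:\tilde X\to Q$ onto a model. Let $\zeta_Q$ be the connection form of $Q$. Along the fibers, $\iota$ is $C^1$ and $\iota^*\zeta_Q=\eta^W$. Let $z:\tilde X\to W'$ be the $W'$-component of $\iota$; it is a proper map. Our task is to make $\iota$ smooth and equivariant.

\emph{Step 2. An action of $\Gamma$ on $Q$.} Each $A_\gamma$ is the linear part of an element $a\in\mathcal G$. In type (N) this holds because naturality of the boundary map gives $A_\gamma e=\det(A_\gamma|_L)e$. The element $a$ is unique up to translation by $W$. The bundle isomorphisms $a\iota\gamma^{-1}$ and $\iota$ differ by a map $S\to W/\Lambda$, which lifts to $W$. Hence there are a unique $\hat\gamma\in\mathcal G$ with linear part $A_\gamma$ and a unique continuous $\mu_\gamma:S\to W$ such that
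\begin{equation}\label{E:mu}
\hat\gamma\,\iota\,\gamma^{-1}=\iota+\mu_\gamma\circ\nu,\qquad\int_S\mu_\gamma=0 .
\end{equation}
By uniqueness, $\gamma\mapsto\hat\gamma$ is a homomorphism and
\begin{equation}\label{E:cocycle}
\mu_{\gamma\gamma'}=\mu_\gamma+A_\gamma\,\mu_{\gamma'}\circ A_\gamma^{-1}.
\end{equation}
In particular $\Gamma$ acts isometrically on $W'$. Put $|\gamma|=|\hat\gamma(0)|$ for this action. From \eqref{E:mu},
\begin{equation}\label{E:z}
\big|\,|z(\gamma^{-1}y)|-|\gamma|\,\big|\le|z(y)|+\|\mu_\gamma\|_\infty .
\end{equation}

\emph{Step 3. For every $\ep>0$ we have $\|\mu_\gamma\|_\infty\le\ep|\gamma|+C_\ep$.} Take a minimal arc from $b$ to $b'$ in $S$, and let $\tau_0$ be the parallel transport of $\zeta_Q$ along it. For $y\in\nu^{-1}(b)$, write $\iota(\tau y)=\tau_0\iota(y)+\phi(y)$. We choose $\phi(y)\in W$ by continuity along the arc, starting from zero. If $c$ is a path from $y$ to $y'$ in the fiber, then
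\[
\phi(y')-\phi(y)=\int_{\tau c}\eta^W-\int_c\eta^W .
\]
On the compact set $\{z=0\}$, $\phi$ is bounded uniformly over all arcs. Every $y$ is joined to this set by a path in its fiber of length at most $C|z(y)|$. So \eqref{E:strip} gives $|\phi(y)|\le\ep|z(y)|+C_\ep$ for every $\ep>0$.

Both $\gamma$ and $\hat\gamma$ preserve horizontal curves. Evaluating \eqref{E:mu} at $y$ and at $\tau y$ therefore gives
\[
\mu_\gamma(b')-\mu_\gamma(b)=A_\gamma\phi'(\gamma^{-1}y)-\phi(y),
\]
where $\phi'$ belongs to the image of the arc under $A_\gamma^{-1}$. Take $y$ with $z(y)=0$, and use \eqref{E:z} and the fact that $\mu_\gamma$ has mean zero. We get $\|\mu_\gamma\|_\infty\le\ep(|\gamma|+\|\mu_\gamma\|_\infty)+C_\ep$, which proves the claim.

\emph{Step 4. Averaging over $\Gamma$.} Let $n_k=\#\{\gamma:|\gamma|\le k\}$. This is finite by \eqref{E:z}, Step 3 and the properness of $z$. Covering the ball of radius $4k$ in $W'$ by $C$ sets of diameter at most $k$ shows that $n_{4k}\le Cn_k$.

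Choose a smooth cutoff $\chi\ge0$ on $W'$, equal to $1$ for $|z|\le2$ and to $0$ for $|z|\ge3$. For large $k$ put
\[
\chi_\gamma(y)=\chi\big(z(\gamma^{-1}y)/k\big),\qquad\lambda_\gamma=\frac{\chi_\gamma}{\sum_{\gamma'}\chi_{\gamma'}},\qquad\iota_k=\iota+\sum_\gamma\lambda_\gamma\,\mu_\gamma\circ\nu .
\]
By \eqref{E:cocycle}, $\hat\gamma\iota_k=\iota_k\gamma$ for all $\gamma$.

Fix a compact set whose translates cover $\tilde X$. On this set, for large $k$, \eqref{E:z} and Step 3 show that $\chi_\gamma=1$ if $|\gamma|\le k$ and $\chi_\gamma=0$ if $|\gamma|>4k$. On $\cV$ we have $|d\chi_\gamma|\le C/k$, hence $\sum_\gamma|d\lambda_\gamma|\le C/k$. Only terms with $\|\mu_\gamma\|_\infty=o(k)$ contribute. Therefore, on $\cV$,
\[
\iota_k^*\zeta_Q-\eta^W=\sum_\gamma(\mu_\gamma\circ\nu)\,d\lambda_\gamma\longrightarrow0\qquad(k\to\infty).
\]
By equivariance the convergence is uniform on $\tilde X$.

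Fix a large $k$. The map $\iota_k$ and its derivative along the fibers are continuous. In local bundle charts we can therefore approximate both uniformly, using smooth maps over $S$. The fibers of $Q$ carry a $\mathcal G$-invariant affine structure, so we can combine these maps by a partition of unity on $X$. This gives a smooth equivariant map $\iota':\tilde X\to Q$ over $S$ for which $\zeta=\iota'^*\zeta_Q$ is as close to $\eta^W$ on $\cV$ as we wish. It is a local diffeomorphism, and hence a diffeomorphism by the completeness argument of Case 1.
\end{proof}

\section{Proof of the main theorem}

We identify $\tilde X$ with $Q$ by Proposition \ref{P:cross}. Then $\Gamma\subset\mathcal G$, with linear part $A$. By Proposition \ref{P:coord}, $g$ is uniformly equivalent to $|dx|^2+|\zeta|^2$ on $[s,\infty)\times Q$. It remains to correct this identification.

\subsection{Averaging over a torus}

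\begin{lem}\label{L:H}
There are a subgroup $\Gamma_0\subset\Gamma$ of finite index and a closed connected abelian group $\mathcal H\subset\mathcal G$, containing $\Gamma_0$ and the translations by $W$, such that $\mathcal H/\Gamma_0$ is compact and $A(\Gamma_0)$ acts trivially on $W$.
\end{lem}

\begin{proof}
We use Bieberbach's theorems \cite[Section 3.2]{Wo}: a discrete group of Euclidean isometries is virtually abelian, and a cocompact one contains a lattice of translations with finite index. If $l\le2$, then $Q=\R^{n-1}$, and we let $\mathcal H$ consist of all translations.

If $l\ge3$, then $\mathcal K$ is a compact linear group. So $\Gamma$ is a discrete group of Euclidean isometries, and it acts properly and cocompactly on $W'$. Choose a free abelian subgroup $\Gamma_0$ of finite index that acts on $W'$ as a lattice of translations. Passing to a further subgroup of finite index, we may assume that the closure of its image in $\mathcal K$ is a torus $\mathbb T$. In type (N), enlarge $\mathbb T$ by the center of $U(2)$. Take $\mathcal H=\mathbb T\times W'$.
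\end{proof}

\begin{prop}\label{P:average}
There are a map $B\in GL(W)$ commuting with $A(\Gamma)$ and an equivariant $C^1$ function $f$ with values in $\R^n$ such that
\begin{equation}\label{E:average}
\vartheta=dx+B\zeta+df+O(\bK(t)),\qquad f=O(t\bK(t)).
\end{equation}
\end{prop}

\begin{proof}
Let $\alpha=\vartheta-dx$. By \eqref{E:coframe}, $\alpha=\eta+O(\bK)$ and $d\alpha=O(\bK/t)$. Write $\beta\equiv\beta'$ if $\beta-\beta'=df+O(\bK)$ for a $\Gamma_0$-equivariant $C^1$ function $f=O(t\bK)$.

Let $Z$ lie in a bounded subset of the Lie algebra of $\mathcal H$, viewed as a vector field. Then $|Z|_g=O(t)$ and $\eta(Z)=O(1)$. Hence $\alpha(Z)=O(t\bK)$ and $d\alpha(Z,\cdot)=O(\bK)$. The flow of $Z$ commutes with $\Gamma_0$ and preserves $|dx|^2+|\zeta|^2$. Integrating Cartan's formula along it gives, uniformly in $Z$,
\begin{equation}\label{E:cartan}
(\exp Z)^*\alpha\equiv\alpha .
\end{equation}

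Let $U_0\supset W$ be the fixed space of the abelian group $A(\Gamma_0)$. On each irreducible summand of $U_0^\perp$, the map $A_\gamma-1$ is invertible for some $\gamma\in\Gamma_0$. Writing $\gamma=\exp Z$ in \eqref{E:cartan} gives $(A_\gamma-1)\alpha\equiv0$. So the component of $\alpha$ in that summand is $\equiv0$.

The $U_0$-components of $\alpha$ and $\eta$ are $\Gamma_0$-invariant. Let $\bar\alpha$ and $\bar\eta$ be their averages over the torus $\mathcal H/\Gamma_0$. Averaging \eqref{E:cartan} over a fundamental parallelepiped gives $\alpha\equiv\bar\alpha$, and $\bar\alpha=\bar\eta+O(\bK)$. For $w\in W$, invariance gives
\[
d\big(\bar\alpha(w^\#)\big)=-d\bar\alpha(w^\#,\cdot)=O(\bK/t).
\]
The slice $\{t\}\times Q/\Gamma_0$ has diameter $O(t)$. So $\bar\eta(w^\#)$ has oscillation $O(\bK(t))$. This function does not depend on $t$, so it is a constant $Bw$, where $B:W\to U_0$ is linear. Now $\bar\eta-B\zeta$ is a fixed bounded form on $Q$ that vanishes on $\cV$, so its $g$-norm is $O(1/t)$. Thus $\alpha\equiv B\zeta$.

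Apply $A_\gamma^{-1}\gamma^*$ to this relation, and average over representatives of $\Gamma_0\backslash\Gamma$. We obtain \eqref{E:average} with $f$ equivariant and with $B:W\to\R^n$ commuting with $A(\Gamma)$.

It remains to see that $B\in GL(W)$. Evaluate \eqref{E:average} on $w^\#$, using $P\vartheta=d\psi+o(1)$ and \eqref{E:coframe}. As $t\to\infty$,
\[
d(\psi-Pf)(w^\#)=PBw+o(1),\qquad d(P^\perp f)(w^\#)=P^\perp\eta(w^\#)-P^\perp Bw+o(1).
\]
Equivariant functions are bounded on each slice, so the left sides have mean zero along complete orbits of $w^\#$. The first identity gives $PB=0$. The second, together with Proposition \ref{P:cross}, gives $|Bw-w|\le|w|/2$.
\end{proof}

By Remark \ref{R:B} we may rename $B\zeta$ as $\zeta$. Our model metric is then $g_0=|dx|^2+|\zeta|^2$.

\subsection{Construction of the diffeomorphism}

\begin{proof}[Proof of Theorem \ref{T:main}]
We correct the base coordinate first and the fiber coordinate second. By \eqref{E:average}, $d(x+Pf)=P\theta+O(\bK)$. Lemma \ref{L:smooth}, with $a_q=0$, gives a smooth equivariant map $x'$ to $L$ such that
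\[
x'-x=O(t\bK),\qquad dx'=P\theta+O(\bK),\qquad r|\na dx'|=O(\bK).
\]

For large $t$, move each point of $(s,\infty)\times Q$ along the $\zeta$-horizontal lift of the segment from $x$ to $x'$ in $L\setminus\{0\}$. This defines an equivariant $C^1$ map $\Phi_1$ to $(0,\infty)\times Q$ with $x\circ\Phi_1=x'$. We have $d\zeta=x^*\Omega$, where $\Omega$ is a closed $2$-form on $L\setminus\{0\}$ with $|\na^k\Omega|=O(|x|^{-2-k})$; it is zero in type (F). The homotopy formula gives $\Phi_1^*\zeta=\zeta+O(1/t)$. Hence
\[
\beta:=\Phi_1^*\zeta+d(P^\perp f)=P^\perp\theta+O(\bK),\qquad d\beta=x'^*\Omega .
\]

The set $x'(\hat B_q)$ lies in the ball of radius $2\delta r(q)$ about $x'(q)$. On that ball $\Omega=da$ with $|\na^ka|=O(r^{-1-k})$. So Lemma \ref{L:smooth} applies to $\beta$ with $a_q=x'^*a$, and yields a $W$-valued function $f'$. Using the action of $W$, define
\[
\Phi=\Phi_1+P^\perp f+f'.
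\]
Then $\theta'=\Phi^*(dx+\zeta)=dx'+\beta+df'$ is a smooth form, and
\begin{equation}\label{E:final}
|\theta'-\theta|+r|\na\theta'|=O(\bK).
\end{equation}
So $\Phi$ is a local diffeomorphism for large $t$. It is smooth, by bootstrapping, because it is $C^1$ and pulls a smooth coframe back to a smooth form. Since $\Phi^*g_0=|\theta'|^2$ and $g=|\theta|^2$, we obtain \eqref{E:main}. Under \eqref{HOAF}, the last part of Lemma \ref{L:smooth} applies both times and gives the higher derivatives.

Finally, pass to the quotient by $\Gamma$. Choose $T$ so that on $\{t\ge T\}$ the map $\Phi$ is a local diffeomorphism with $t/2\le t\circ\Phi\le2t$. It is proper over $E_0=\{t>2T\}$, hence a covering there. Each component of $\Phi^{-1}(E_0)$ is unbounded, so it meets the connected subset $\{t>4T\}$. Thus the covering is connected. By equivariance it is onto on fundamental groups, so it is a diffeomorphism.
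\end{proof}

\subsection{Fast decay}

\begin{proof}[Proof of Theorem \ref{T:fast}]
Return to the proof of Proposition \ref{P:coord}, and put $\varepsilon(r)=r^{-1}\int_{cr}^\infty K$ with $c$ small. For every $Y\in T\tilde X$, the $t$-derivative of $J_Y(t)-t\,d\nu(Y)$ is $O(K_0(t/2))|Y|$. This is now integrable, since $\int_t^\infty K_0\le\int_t^\infty K$. So $J(t)-t\,d\nu$ converges uniformly to an equivariant form $\eta_1$ on $\tilde X$, which agrees with $\eta$ on $\cV$. Treating $\cV$ and $\cV^\perp$ separately as before, we get
\[
dx+\eta_1=\theta+O(\varepsilon).
\]
In the fixed metric of $\tilde X$, \eqref{E:coframe} gives $|dJ(t)|=O(tK_0(t/4))$, which tends to zero. Hence $\eta_1$ is closed. As $\tilde X$ is simply connected, all periods of $\eta^W$ along the fibers vanish, and the model has type (F).

Lemma \ref{L:smooth} turns $dx+\eta_1$ into a smooth closed equivariant coframe $\theta'$ with $|\theta'-\theta|+r|\na\theta'|=O(\varepsilon(r/2))$. The metric $g_1=|\theta'|^2$ is flat, descends to $E$, and satisfies the estimate with $c/2$ in place of $c$.
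\end{proof}

\subsection{Topology and tangent cones}

\begin{proof}[Proof of Corollary \ref{C:main}]
In type (N) we have $\Gamma\subset O(4)\times\Isom(W')$, so $E_0$ is diffeomorphic to a model of type (F) with $l=4$.

Take $\Gamma_0$ from Lemma \ref{L:H}. If $l\le2$, then $Q/\Gamma_0$ is a torus, and we let any subtorus of dimension $n-l$ act. If $l\ge3$, extend the homomorphism $\Gamma_0\to\mathbb T$ to $W'$. The graph of the extension defines a free isometric action of $W'/\Gamma_0$. It identifies $Q/\Gamma_0$ with $S^k\times W'/\Gamma_0$, where $k=l-1$ in type (F) and $k=3$ in type (N). In type (N) we add the Hopf circle to the action. The orbit space is $S^{l-1}$. This proves (i) and (ii).

By \eqref{E:main}, $|dt|_g$ and $|\partial_t|_g$ tend to $1$, so $t/r\to1$. The $g_0$-volume of $\{t\}\times Q/\Gamma$ is a constant multiple of $t^{l-1}$, which gives (iii).

For (iv), let $G$ be the closure of the image of $\Gamma$ in $\Isom(S)$. On each annulus $[a,b]\times Q/\Gamma$, the rescaled model metrics are $dt^2+t^2|d\nu|^2+\ep^2|\zeta|^2$. As $\ep\to0$, their distance functions decrease to the pullback of the distance on the corresponding annulus of the cone over $S/G$. The convergence is uniform by Dini's theorem, so this cone is the tangent cone. The identity component of $G$ is abelian because $\Gamma$ is virtually abelian. If $l\le2$, then $S/G$ is a point, a segment or a circle.

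Finally, if $\Gamma$ is trivial, then $Q$ is compact. So $Q=S^{n-1}$ in type (F) and $Q=S^3$ in type (N), which is (v).
\end{proof}

\begin{rem}\label{R:SHC}
Assume \eqref{SHC}, and suppose that $\gamma\in\Gamma$ moves some point of $S$ by less than $\kappa/2$. For $y$ over that point and $t$ large, the points $(t,y)$ and $(t,\gamma y)$ are joined by a geodesic of length less than $\kappa r$. By \eqref{E:final}, the resulting loop in $E$ has holonomy $A_\gamma^{\pm1}+o(1)$. Hence $A_\gamma=1$, and $\gamma$ is a translation by an element of $W$.

So $\Gamma$, modulo its subgroup of such translations, acts freely and properly discontinuously on $S$. Then $E_0$ is a bundle over the end of the flat cone over $S/G$, and all its fibers are isometric to one flat torus. This is the fibration of \cite[Theorem 1.2]{CL}.
\end{rem}

\section{Further discussion}

We close with two questions that the arguments above leave open.

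\begin{quest}
Which ends occur if one assumes only $|Rm|=o(r^{-2})$ and a cone structure at infinity, as in \emph{\cite{PT,LS}}?
\end{quest}

Our construction of the flat connection uses the integrability of $K(s)/s$ and does not extend to that class.

\begin{quest}
Let $M$ be Ricci-flat with \eqref{AF} and $3\le l<n$. Is $|Rm|=O(r^{-l})$?
\end{quest}

This is a form of \cite[Question 7.1]{CL} with no holonomy hypothesis. Products of Euclidean Schwarzschild metrics with flat tori show that no faster rate holds in general.

\end{document}
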